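\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}

\begin{document}
\title[Complex submanifolds with pinched negative curvature]
{Complex submanifolds of Euclidean spaces with pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that complex hyperbolic space of any dimension
admits almost isometric proper holomorphic embeddings into
finite-dimensional Euclidean spaces. The images are closed complex
submanifolds whose Riemannian sectional curvature is negative and almost
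quarter-pinched. We also construct complete, negatively curved complex
submanifolds of Euclidean balls with prescribed curvature growth. This
determines how slowly the curvature and the volume of a complete bounded
minimal submanifold can grow when the codimension is unrestricted.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bochner \cite{Bochner} and Calabi \cite{Calabi} showed that no open piece
of complex hyperbolic space admits an isometric holomorphic immersion into
a Euclidean space $\C^N$. In 1977, Yang \cite{Yang} asked whether a complete
complex submanifold of $\C^N$ can nevertheless have holomorphic sectional
curvature bounded above by a negative constant, and whether it can be
bounded. We consider both questions for the Riemannian sectional curvature,
whose negativity is a much stronger condition in complex dimension $n\ge2$.

We equip the unit ball $\B^n\subset\C^n$ with the complex hyperbolic
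metric
\[
	|v|_g^2=\frac{|v|^2}{1-|z|^2}+\frac{|\langle v,z\rangle|^2}{(1-|z|^2)^2},
	\qquad v\in T_z\B^n,
\]
which is the Levi form of $-\log(1-|z|^2)$. Its sectional curvature $K_g$
takes values in $[-4,-1]$. The sectional curvature of the metric induced by an
immersion $F$ is denoted by $K_F$, and $F$ is called {\em complete} if
this metric is complete.

\begin{definition}
A holomorphic map $F$ from a Hermitian manifold $(X,g)$ to $\C^N$ is
{\em $\epsilon$-isometric} if
$(1-\epsilon)|v|_g\le |dF(v)|\le(1+\epsilon)|v|_g$ for all $v\in TX$.
\end{definition}

The earlier results closest to ours are the following.

\begin{enumerate}[\rm (a)]
\item Yang \cite{Yang} answered his first question negatively for
hypersurfaces, and observed that a positive answer to the second gives
one to the first in higher codimension. Complete bounded complex curves were
found by Jones \cite{Jones}. Globevnik \cite{Globevnik} constructed complete
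closed hypersurfaces in balls, and Drinovec Drnov\v sek \cite{Drinovec}
complete proper embeddings of strongly pseudoconvex domains into balls.
\item Mohsen \cite{Mohsen} constructed complete intersections with negative
holomorphic bisectional curvature. Those in abelian varieties lift to closed
submanifolds of $\C^N$ with pinched negative bisectional curvature.
In dimension $n\ge2$ the lifts are simply connected but not contractible,
so their sectional curvature is positive somewhere.
\item Ramey and Ullrich \cite{RameyUllrich} found a holomorphic map
$\B^1\to\C^2$ inducing a metric comparable to $g$. Kazhdan's theorem
on towers of compact Riemann surfaces (see \cite[Appendix]{McMullen}) gives
$\epsilon$-isometric immersions of $\B^1$ as lifts of Abel--Jacobi maps.
These lifts are neither injective nor proper.
\end{enumerate}

We know of no earlier example of a complete complex submanifold of $\C^N$
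of dimension $n\ge2$ with sectional curvature bounded above by a negative
constant. Our first main result gives closed examples which are as close
to complex hyperbolic space as desired.

\begin{theorem}\label{th:pinched}
For every $n\ge1$ and $\epsilon\in(0,1)$ there are an integer $N$ and an
$\epsilon$-isometric proper holomorphic embedding $F:\B^n\to\C^N$ such that
\[
	-4-\epsilon\le K_F\le -1+\epsilon .
\]
\end{theorem}

By Montel's theorem and the result of Bochner and Calabi, $N$ must tend to
infinity as $\epsilon\to0$. Together with a theorem of Di Scala, Ishi, and Loi
\cite{DIL}, Theorem \ref{th:pinched} gives the following classification.

\begin{corollary}\label{cor:homogeneous}
A connected homogeneous K\"ahler manifold admits, for every $\epsilon>0$, an
$\epsilon$-isometric holomorphic map into some $\C^N$ if and only if it is
a product of a flat $\C^k$ and complex hyperbolic spaces, each with a
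constant multiple of its standard metric.
\end{corollary}

We now turn to bounded submanifolds. After Nadirashvili \cite{Nadirashvili}
had constructed a complete bounded minimal surface in $\R^3$, Yau \cite{Yau}
asked for the precise asymptotic behaviour of such surfaces, whose curvature
is necessarily unbounded. A complete bounded minimal submanifold is
stochastically incomplete \cite{PRS}, and this forces a certain growth of
its curvature \cite{Hsu} and volume \cite{Grigoryan}. Our second main result
shows that these restrictions are sharp in high codimension, even for
complex submanifolds. Here $r$ denotes the intrinsic distance from a base point.

\begin{theorem}\label{th:growth}
For every $n\ge1$ there is an integer $N$ such that the following are
equivalent for every continuous nondecreasing function
$\kappa:[0,\infty)\to(0,\infty)$.
\begin{enumerate}[\rm (a)]
\item $\int_0^\infty dr/\kappa(r)<\infty$.
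\item There is a complete proper holomorphic embedding $F$ of $\B^n$ into a
ball of finite radius in $\C^N$ such that $-\kappa(r)^2\le K_F<0$ and
$K_F\to-\infty$ uniformly as $r\to\infty$.
\item Some Euclidean space contains a complete, connected, bounded, immersed
minimal submanifold of dimension at least $2$ with sectional curvature at
least $-\kappa(r)^2$.
\end{enumerate}
\end{theorem}

The new implication is (a)$\Rightarrow$(b). For example, the lower curvature
bound $-r^2(\log r)^{\alpha}$ for large $r$ is possible precisely when
$\alpha>2$. The same examples settle the question for volume.

\begin{corollary}\label{cor:volume}
Let $\omega:[1,\infty)\to(0,\infty)$ be continuous, with $\omega(r)/r$
nondecreasing. There is a complete bounded minimal submanifold of a Euclidean
space whose geodesic balls about a base point have volume at most
$e^{\omega(r)}$ for large $r$ if and only if
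$\int_1^\infty r\,dr/\omega(r)<\infty$. It can then be chosen as a properly
embedded copy of $\B^n$ in a ball, for any $n\ge 1$.
\end{corollary}

Our method needs high codimension, and it does not answer Yau's question for
surfaces in $\R^3$; see Problem \ref{prob:codim}.

All these results are deduced in Section \ref{sec:applications} from
Theorem \ref{th:main}, which is proved in Sections \ref{sec:embedding} and
\ref{sec:proper}. The embedding is a series of normalised Bergman kernels
centred at the points of a hyperbolic net, as in the atomic decompositions of
Coifman and Rochberg \cite{CoifmanRochberg}. Nearby terms point in orthogonal
directions, while distant terms may share a direction. This way of bounding
the number of directions is familiar from the work of Nash \cite{Nash} and
Donaldson \cite{Donaldson}. Each new term is also orthogonal to the current
position vector, as in the constructions of proper maps into balls by L\o w
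\cite{Low} and Forstneri\v c \cite{Forstneric}. We show that the two
requirements together control both the induced metric and the norm of the map.

\section{Bergman kernels and the hyperbolic metric}\label{sec:kernels}

In this section we collect the estimates needed for the construction.
Fix $n\ge1$ and write $\B=\B^n$, $m=n+1$, and $\rho(z)=1-|z|^2$.
The letter $C$ denotes constants depending only on $n$, and further
dependence is indicated by a subscript. We write $x\asymp y$ if
$x/C\le y\le Cx$.

Let $d$ be the distance function of $g$; Lipschitz conditions on $\B$ refer
to $d$. Set $t(z)=d(0,z)$ for $z\in\B$ and $t(z)=\infty$ for $z\in b\B$.
Recall that
\begin{equation}\label{eq:cosh}
	\cosh d(z,p)=\frac{|1-\langle z,p\rangle|}{\sqrt{\rho(z)\rho(p)}},
	\qquad \cosh t(z)=\rho(z)^{-1/2}.
\end{equation}
We denote by $|d\phi|_g$ the operator norm of the differential of $\phi$.
For a holomorphic function $\phi$ we have
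$|d\phi|_g^2=\rho\,(\sum_k|\partial_k\phi|^2-|\sum_k z_k\partial_k\phi|^2)$.
For $p\in\B$ and $\gamma>0$ set
\[
	u_p(z)=\frac{\rho(p)}{1-\langle z,p\rangle},\qquad
	\psi_p=u_p^m,\qquad
	E_\gamma(z,p)=|u_p(z)|^n e^{-\gamma d(z,p)} .
\]
Thus $\psi_p$ is the Bergman kernel normalised by $\psi_p(p)=1$, and
$0<|u_p|\le2$ on $\overline\B$.

\begin{lemma}\label{lem:pointwise}
\begin{enumerate}[\rm (a)]
\item For every $z\in\overline\B$, the function $p\mapsto\log u_p(z)$ is
$4$-Lipschitz.
\item $|d\psi_p(z)|_g\le C|u_p(z)|^{n+1/2}e^{-d(z,p)}\le CE_1(z,p)$.
\item If $d(p,q)\le1$, then
$|d\psi_q(z)-d\psi_p(z)|_g\le C\,d(p,q)E_1(z,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l_p(z)=\log(1-\langle z,p\rangle)$. For $|p|\le 1$ we have
$|p|^2-|\langle z,p\rangle|^2\le2|1-\langle z,p\rangle|$, and hence
\[
	|dl_p(z)|_g^2=
	\frac{\rho(z)(|p|^2-|\langle z,p\rangle|^2)}{|1-\langle z,p\rangle|^2}
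	\le\frac{2\rho(z)}{|1-\langle z,p\rangle|}\le4 .
\]
By symmetry, $p\mapsto l_p(z)$ is $2$-Lipschitz for $z\in\overline\B$.
So is $\log\rho=-2\log\cosh t$, and (a) follows.
By \eqref{eq:cosh}, the same estimate gives
\begin{equation}\label{eq:dl}
	|dl_p(z)|_g\le\frac{\sqrt2\,|u_p(z)|^{-1/2}}{\cosh d(z,p)}
	\le C|u_p(z)|^{-1/2}e^{-d(z,p)} .
\end{equation}
Since $d\psi_p=-m\psi_p\,dl_p$, this proves (b).

For (c), fix $v\in T_z\B$ with $|v|_g=1$. The function $q\mapsto dl_q(v)$ is
antiholomorphic. On the ball $d(p,q)\le2$ it is bounded by a constant times
the right hand side of \eqref{eq:dl}, in view of (a). Moving $p$ to the origin
by an automorphism and applying the Cauchy estimates, we get a bound of the
same form for its Lipschitz constant on the ball $d(p,q)\le1$.
On this ball we also have $|\psi_q(z)-\psi_p(z)|\le C\,d(p,q)|\psi_p(z)|$
by (a). These two estimates give (c).
\end{proof}

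Let $d\lambda=c_n\rho^{-n-1}dV$ be the invariant measure on $\B$,
where $dV$ is Lebesgue measure and $c_n=\Gamma(m)^2/(\pi^n m!)$.

\begin{lemma}\label{lem:integrals}
\begin{enumerate}[\rm (a)]
\item For $\gamma>0$ and $z\in\B$ we have
$\int_\B E_\gamma(z,p)\,d\lambda(p)\le C_\gamma$.
\item Let $\alpha\in\{n+\frac12,\,2m\}$ and $z\in\overline\B$. For every
measurable function $f\ge0$ on $[0,\infty)$,
\begin{multline*}
	\int_\B f(t(p))\,|u_p(z)|^\alpha\,d\lambda(p)\\
	\asymp\int_0^\infty f(s)(\tanh s)^{2n-1}
	\min\bigl\{1,e^{-2(\alpha-n)(s-t(z))}\bigr\}\,ds .
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Forelli--Rudin estimates \cite[Proposition 1.4.10]{Rudin}:
for $c>0$, $\beta>-1$, and $w\in\B$, both integrals
\[
	\int_\B\frac{\rho(p)^\beta\,dV(p)}{|1-\langle w,p\rangle|^{n+1+\beta+c}},
	\qquad
	\int_{b\B}\frac{dS(\zeta)}{|1-\langle w,\zeta\rangle|^{n+c}}
\]
are comparable to $\rho(w)^{-c}$, with constants independent of $w$. Here $dS$ is
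the surface measure. By \eqref{eq:cosh},
\[
	E_\gamma(z,p)\le
	\frac{\rho(p)^{n+\gamma/2}\rho(z)^{\gamma/2}}{|1-\langle z,p\rangle|^{n+\gamma}},
\]
so (a) follows from the first estimate with $\beta=\gamma/2-1$ and
$c=\gamma/2$.

For (b), write $p=x\zeta$ with $x=\tanh s$ and $\zeta\in b\B$. Then
$d\lambda=c_nx^{2n-1}(1-x^2)^{-n}ds\,dS$. By the second estimate with $w=xz$,
the integral in (b) is comparable to
\[
	\int_0^\infty f(s)\,x^{2n-1}\Bigl(\frac{1-x^2}{\rho(xz)}\Bigr)^{\alpha-n}ds .
\]
It remains to note that $\rho(xz)\asymp\max\{1-x^2,\rho(z)\}$,
$1-x^2\asymp e^{-2s}$, and $\rho(z)\asymp e^{-2t(z)}$.
\end{proof}

The next lemma says that the functions $\psi_p$, together with finitely many
polynomials, almost reproduce the metric $g$.

\begin{lemma}\label{lem:reproduce}
For every $\eta>0$ there is a holomorphic polynomial map $P$ from $\C^n$ to a
Euclidean space such that $|P(z)|$ depends only on $|z|$, the first $n$
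components of $P$ form a nonzero multiple of $z$, and
\[
	(1-\eta)|v|_g^2\le|dP(v)|^2+\int_\B|d\psi_p(v)|^2\,d\lambda(p)\le|v|_g^2,
	\qquad v\in T\B .
\]
\end{lemma}

\begin{proof}
We have
\[
	\psi_p(z)=\rho(p)^m\sum_{k\ge0}\frac{\Gamma(m+k)}{\Gamma(m)\,k!}
	\langle z,p\rangle^k,
	\qquad
	\int_\B|p_1|^{2k}\rho(p)^m\,dV=\frac{\pi^n\,k!\,m!}{\Gamma(2m+k)},
\]
where $p_1$ is the first coordinate of $p$.
By orthogonality of the terms of the series,
\[
	\int_\B|\psi_p(z)|^2\,d\lambda(p)=\sum_{k\ge0}b_k|z|^{2k},
	\qquad b_k=\frac{\Gamma(m+k)^2}{k!\,\Gamma(2m+k)} .
\]
For $k\ge1$ the number $kb_k=\prod_{j=0}^{m-1}\frac{k+j}{k+m+j}$ is less
than $1$, and it tends to $1$ as $k\to\infty$. Choose $k_0\ge1$ such that
$kb_k\ge1-\eta$ for $k>k_0$, and set
\[
	P(z)=\bigl(\sqrt{1/k-b_k}\;z^{\otimes k}\bigr)_{1\le k\le k_0}.
\]
For each $k\ge1$, the coefficient of $|z|^{2k}$ in
$|P|^2+\int|\psi_p|^2d\lambda$ then lies between $(1-\eta)/k$ and $1/k$.
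The functions $|z|^{2k}$ are plurisubharmonic and
$-\log\rho=\sum_{k\ge1}|z|^{2k}/k$, so the result follows by taking Levi forms.
\end{proof}

For holomorphic maps, control of the induced metric gives control of
its curvature, uniformly in the dimension of the target.

\begin{lemma}\label{lem:curvature}
For every $\epsilon>0$ there is $\epsilon_1=\epsilon_1(n,\epsilon)>0$ with the
following property. If $z\in\B$ and $G$ is an $\epsilon_1$-isometric
holomorphic map from the ball $\{d(\cdot,z)<1\}$ to any $\C^N$, then
$|K_G(\Pi)-K_g(\Pi)|\le\epsilon$ for every real $2$-plane $\Pi\subset T_z\B$.
\end{lemma}

\begin{proof}
By homogeneity we may take $z=0$. Let $G_\nu$ be $\epsilon_\nu$-isometric maps
with $\epsilon_\nu\to0$. The Cauchy estimates for maps into a Hilbert space
do not depend on its dimension. Hence all derivatives of the metric
coefficients $\langle\partial_iG_\nu,\partial_jG_\nu\rangle$ are locally
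bounded, uniformly in $\nu$. These coefficients converge uniformly to those of
$g$, so by the Arzel\`a--Ascoli theorem they converge in $C^2$ near $0$.
Therefore $K_{G_\nu}\to K_g$ uniformly on the planes at $0$, which proves the
lemma.
\end{proof}

\section{Almost isometric embeddings of the ball}\label{sec:embedding}

In this section and the next we prove the following result, in which the
metric $g$ may be rescaled by a slowly varying radial factor.

\begin{theorem}\label{th:main}
Given $n\ge1$ and $\epsilon\in(0,1)$, there are an integer $N$ and a number
$\delta>0$ with the following property. Let $a:[0,\infty)\to(0,\infty)$ be
such that $\log a$ is $\delta$-Lipschitz, and write $a(z)=a(t(z))$ for
$z\in\B$. Then there is an injective holomorphic immersion $F:\B\to\C^N$
satisfying these conditions.
\begin{enumerate}[\rm (i)]
\item $(1-\epsilon)a(z)|v|_g\le|dF(v)|\le(1+\epsilon)a(z)|v|_g$
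for all $v\in T_z\B$.
\item $|a(z)^2K_F(\Pi)-K_g(\Pi)|\le\epsilon$ for all real $2$-planes
$\Pi\subset T_z\B$.
\item If $\int_0^\infty a(s)^2ds=\infty$, then $F$ is a proper map to $\C^N$.
Otherwise, $F$ is a proper map to a ball of finite radius.
\end{enumerate}
\end{theorem}

The construction depends on small numbers $\eta,\sigma\in(0,\frac12]$ and
$\delta\in(0,\frac1{128}]$, and on a large number $L$. They are chosen in the
order $\eta,\sigma,L,\delta$. Each is required to be sufficiently small or large
in terms of $n$, $\epsilon$, and its predecessors. None of them depends on $a$.

Choose a maximal set $\{p_1,p_2,\ldots\}\subset\B$ with mutual distances at
least $\sigma$, and number it so that $t(p_1)\le t(p_2)\le\cdots$.
Assigning to each point a nearest $p_j$, we get a partition of $\B$ into Borel
sets $Q_j$ with
\[
	\{d(\cdot,p_j)<\sigma/2\}\subset Q_j\subset\{d(\cdot,p_j)\le\sigma\}.
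\]
Write $\lambda_j=\lambda(Q_j)$, $a_j=a(p_j)$, $u_j=u_{p_j}$, and
$\psi_j=\psi_{p_j}$. Since $\lambda$ is invariant, we have
$1/C_\sigma\le\lambda_j\le C$, and there is an integer $N_0=N_0(n,\sigma,L)$
such that every closed ball of radius $2L$ contains at most $N_0$ of the
points $p_j$.

Let $0<\gamma\le1$. By Lemma \ref{lem:pointwise} (a), we have
$E_\gamma(z,p)\asymp E_\gamma(z,p_j)$ for $p\in Q_j$. Hence
Lemma \ref{lem:integrals} (a) gives
\begin{equation}\label{eq:sum}
	\sum_j\lambda_jE_\gamma(z,p_j)\le C_\gamma .
\end{equation}
If $b:\B\to(0,\infty)$ is such that $\log b$ is $(\gamma/8)$-Lipschitz, then
\[
	b(p_j)E_\gamma(z,p_j)\le b(z)e^{-\gamma d(z,p_j)/2}E_{\gamma/4}(z,p_j).
\]
It follows that for every $z\in\B$ and $\ell\in\R$,
\begin{equation}\label{eq:tail}
	\sum_{j:\ d(z,p_j)\ge\ell}b(p_j)\lambda_jE_\gamma(z,p_j)
	\le C_\gamma\,b(z)\,e^{-\gamma\ell/2}.
\end{equation}

We now choose numbers $c_j>0$ and unit vectors $e_j\in\C^{N_0+1}$ by induction.
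Assuming that they have been chosen for all indices less than $j$, set
\[
	H_j=\sum_{i<j}c_i\psi_ie_i,\qquad
	W_j=|H_j|^2-\sum_{i<j}\int_{Q_i}a(p)^2|\psi_p|^2\,d\lambda(p).
\]
In particular, $H_1=0$ and $W_1=0$. Choose $e_j$ and $c_j$ as follows.
\begin{enumerate}[\rm (A)]
\item $e_j$ is orthogonal to every $e_i$ with $i<j$ and $d(p_i,p_j)\le2L$.
\item $e_j$ is orthogonal to $H_j(p_j)$.
\item $c_j^2=\theta_ja_j^2\lambda_j$, where $\theta_j=1-\eta$ if
$W_j(p_j)>0$, and $\theta_j=1+\eta$ otherwise.
\end{enumerate}
Conditions (A) and (B) amount to at most $N_0$ linear equations, so $e_j$
exists. Note that
\begin{equation}\label{eq:cj}
	c_j\le C_\sigma a_j\lambda_j .
\end{equation}
On a compact subset of $\B$ we have $|\psi_j|=O(\rho(p_j)^m)$. Moreover,
\[
	\sum_ja_j\lambda_j\rho(p_j)^m\le C\int_\B a\,dV<\infty
\]
because $a\le2a(0)\rho^{-\delta/2}$. Thus $H_j$ converges locally uniformly to a
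holomorphic map $H:\B\to\C^{N_0+1}$. With $P$ as in Lemma \ref{lem:reproduce},
we define
\[
	F=(a(0)P,\,H):\B\to\C^N .
\]
The dimension $N$ does not depend on $a$. The first $n$ components show that
$F$ is an injective immersion.

\begin{proof}[Proof of Theorem \ref{th:main} {\rm (i)} and {\rm (ii)}]
Fix $v\in T_z\B$ with $|v|_g=1$, and set $x_j=d\psi_j(v)$ and
$d_j=d(z,p_j)$. By Lemma \ref{lem:pointwise} (b) we have
$|x_j|\le CE_1(z,p_j)\le C$. Part (c) of that lemma and \eqref{eq:sum} give
\[
	\Bigl|\sum_j\lambda_j|x_j|^2-\int_\B|d\psi_p(v)|^2d\lambda(p)\Bigr|
	\le C\sigma .
\]
Since $|a_j^2/a(z)^2-1|\le e^{2\delta d_j}-1\le4\delta e^{d_j/2}$, we also have
\[
	\sum_j\Bigl|\frac{a_j^2}{a(z)^2}-1\Bigr|\lambda_j|x_j|^2
	\le C\delta\sum_j\lambda_jE_{1/2}(z,p_j)\le C\delta .
\]
Hence the number $S=(\sum_jc_j^2|x_j|^2)^{1/2}$ satisfies
\begin{equation}\label{eq:S}
	\Bigl|\frac{S^2}{a(z)^2}-\int_\B|d\psi_p(v)|^2d\lambda(p)\Bigr|
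	\le C(\eta+\sigma+\delta).
\end{equation}
In particular, $S\le Ca(z)$.

By (A), the vectors $e_j$ with $d_j<L$ are orthonormal. Therefore both
$|dH(v)|$ and $S$ differ from $(\sum_{d_j<L}c_j^2|x_j|^2)^{1/2}$ by at most
$\sum_{d_j\ge L}c_j|x_j|$. By \eqref{eq:cj} and \eqref{eq:tail}, with
$\gamma=1$ and $b=a$, we obtain
\begin{equation}\label{eq:dH}
	\bigl||dH(v)|-S\bigr|\le C_\sigma a(z)e^{-L/2}.
\end{equation}
Finally, $|dP(v)|^2\le C_\eta\rho(z)\le C_\eta e^{-2t(z)}$, and so
\begin{equation}\label{eq:dP}
	\Bigl|\frac{a(0)^2}{a(z)^2}-1\Bigr|\,|dP(v)|^2
	\le4\delta e^{t(z)/2}|dP(v)|^2\le C_\eta\delta .
\end{equation}
Combining \eqref{eq:S}--\eqref{eq:dP} with Lemma \ref{lem:reproduce} gives
\[
	\Bigl|\frac{|dF(v)|^2}{a(z)^2}-1\Bigr|
	\le C(\eta+\sigma)+C_\sigma e^{-L/2}+C_\eta\delta .
\]
The right hand side can be made as small as desired by choosing
$\eta,\sigma,L,\delta$ in this order. This proves (i).

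On the ball $\{d(\cdot,z)<1\}$, the quotient $a/a(z)$ lies between
$e^{-\delta}$ and $e^\delta$. We may therefore also arrange that, for every
$z$, the map $G=F/a(z)$ is $\epsilon_1$-isometric on this ball, with
$\epsilon_1$ as in Lemma \ref{lem:curvature}. Since $K_G=a(z)^2K_F$,
condition (ii) follows.
\end{proof}

\section{The embeddings are proper}\label{sec:proper}

In this section we use (B) and (C) to prove Theorem \ref{th:main} (iii).
The following lemma bounds the oscillation of a function built from the
terms that precede the $j$-th one. It will be applied twice.

\begin{lemma}\label{lem:oscillation}
Let $\gamma\in\{1,\frac18\}$, and let $b:\B\to(0,\infty)$ be such that $\log b$
is $(\gamma/8)$-Lipschitz. Fix an index $j$ and a number $\ell\ge0$, and let
$J$ be a set of indices $i<j$ with $d(p_i,p_j)\ge2\ell$. If a smooth function
$\phi:\B\to\C$ satisfies
\[
	|d\phi(z)|_g\le\sum_{i\in J}b(p_i)\lambda_iE_\gamma(z,p_i),\qquad z\in\B,
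\]
then for every $z\in\B$ we have
\[
	|\phi(z)-\phi(p_j)|+e^{\gamma d(z,p_j)/8}|d\phi(z)|_g
	\le C\,b(p_j)\,e^{-\gamma\ell/4}\,|u_j(z)|^{-1/2}.
\]
\end{lemma}

\begin{proof}
Set $s=d(z,p_j)$ and $\beta(z)=s-t(z)+t(p_j)\ge0$. By \eqref{eq:cosh},
\begin{equation}\label{eq:beta}
	e^{\beta(z)}\le\frac{4\cosh s\,\cosh t(p_j)}{\cosh t(z)}=\frac4{|u_j(z)|}.
\end{equation}
Let $i\in J$. Then $d(z,p_i)\ge2\ell-s$. Since $t(p_i)\le t(p_j)$, we also have
\[
	d(z,p_i)\ge t(z)-t(p_j)=s-\beta(z).
\]
Averaging these inequalities with the
weights $\frac14$ and $\frac34$ gives $d(z,p_i)\ge\ell/2+s/2-\beta(z)$.
From \eqref{eq:tail} and $b(z)\le b(p_j)e^{\gamma s/8}$ we conclude that
\begin{equation}\label{eq:dphi}
	|d\phi(z)|_g\le C\,b(p_j)\,e^{-\gamma\ell/4}e^{-\gamma s/8}e^{\beta(z)/2}.
\end{equation}
As $t$ is $1$-Lipschitz, the function $\beta$ is nondecreasing along the
geodesic from $p_j$ to $z$. Integrating \eqref{eq:dphi} along this geodesic
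yields
\[
	|\phi(z)-\phi(p_j)|\le Cb(p_j)e^{-\gamma\ell/4}e^{\beta(z)/2}.
\]
The lemma now follows from \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} {\rm (iii)}]
We first estimate the increments $V_j=W_{j+1}-W_j$. Setting
$f_j=\langle H_j,e_j\rangle$, we have
\begin{equation}\label{eq:Vj}
	V_j=c_j^2|\psi_j|^2+2c_j\operatorname{Re}(\psi_j\bar f_j)
	-\int_{Q_j}a(p)^2|\psi_p|^2\,d\lambda(p).
\end{equation}
By (A), $f_j$ is the sum of the terms $c_i\langle e_i,e_j\rangle\psi_i$ with
$i<j$ and $d(p_i,p_j)>2L$. By (B), $f_j(p_j)=0$. In view of \eqref{eq:cj} and
Lemma \ref{lem:pointwise} (b), we can apply Lemma \ref{lem:oscillation} to
$f_j/C_\sigma$ with $\gamma=1$, $b=a$, and $\ell=L$. This gives
\begin{equation}\label{eq:fj}
	|f_j(z)|+e^{d(z,p_j)/8}|df_j(z)|_g
	\le C_\sigma a_je^{-L/4}|u_j(z)|^{-1/2}.
\end{equation}
Consider the following continuous functions on $\overline\B$:
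\[
	\nu_j=a_j^2\lambda_j|u_j|^{n+1/2},\qquad
	\mu_j=a_j^2\lambda_j|\psi_j|^2=|u_j|^{n+3/2}\nu_j\le C\nu_j .
\]
The first term in \eqref{eq:Vj} equals $\theta_j\mu_j$. By
Lemma \ref{lem:pointwise} (a), the integral differs from $\mu_j$ by at most
$C\sigma\mu_j$. The middle term is estimated by \eqref{eq:cj} and
\eqref{eq:fj}. Thus
\begin{equation}\label{eq:increment}
	|V_j-(\theta_j-1)\mu_j|\le(C\sigma+C_\sigma e^{-L/4})\,\nu_j .
\end{equation}

Next we differentiate \eqref{eq:Vj}. By Lemma \ref{lem:pointwise} (b), the
differentials of the first and last terms are bounded by
$Ca_j^2\lambda_jE_1(\cdot,p_j)$. The same lemma and \eqref{eq:fj} give
\[
	|d\psi_j|_g|f_j|+|\psi_j||df_j|_g\le C_\sigma a_jE_{1/8}(\cdot,p_j).
\]
Hence $|dV_j|_g\le C_\sigma a_j^2\lambda_jE_{1/8}(\cdot,p_j)$.
Since $\delta\le\frac1{128}$, Lemma \ref{lem:oscillation} applies to
$W_j/C_\sigma=\sum_{i<j}V_i/C_\sigma$ with $\gamma=\frac18$, $b=a^2$, and
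$\ell=0$. We obtain
\begin{equation}\label{eq:Wj}
	|W_j(z)-W_j(p_j)|\le C_\sigma a_j^2\,|u_j(z)|^{-1/2}.
\end{equation}
By continuity, \eqref{eq:increment} and \eqref{eq:Wj} hold on $\overline\B$.

To sum the increments, set
\begin{gather*}
	I(z)=\int_\B a(p)^2|\psi_p(z)|^2d\lambda(p),\\
	A(z)=\int_0^{t(z)+1}a(s)^2ds,\qquad
	T_k=\int_{t(p_k)}^\infty a(s)^2ds .
\end{gather*}
By Lemma \ref{lem:pointwise} (a), the functions $\nu_j$ and $\mu_j$ are
comparable to $\int_{Q_j}a(p)^2|u_p|^\alpha d\lambda(p)$ with
$\alpha=n+\frac12$ and $\alpha=2m$, respectively. We apply
Lemma \ref{lem:integrals} (b) with $f=a^2$. Since $\log a$ is
$\delta$-Lipschitz,
\[
	\int_{t(z)}^\infty a(s)^2e^{-(s-t(z))}ds\le CA(z),\qquad
	\int_{1/2}^{t(z)+1}a(s)^2ds\asymp A(z).
\]
Therefore
\begin{equation}\label{eq:A}
	I\asymp A\quad\text{and}\quad\sum_j\nu_j\le CA\quad\text{on }\B .
\end{equation}
The set $\bigcup_{j\ge k}Q_j$ contains $\{t>t(p_k)+1\}$ and is contained in
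$\{t\ge t(p_k)-1\}$. Moving the lower limit in $T_k$ by at most $1$ within
$[0,\infty)$ changes it by a factor of at most $e^{2\delta}$. So the same lemma
gives a constant $C_1=C_1(n)\ge1$ such that for every $k$,
\begin{equation}\label{eq:T}
	\sum_{j\ge k}\nu_j\le C_1T_k\ \text{ on }\overline\B,\qquad
	\sum_{j\ge k}\mu_j\ge T_k/C_1\ \text{ on }b\B .
\end{equation}

Set $\tau=\eta/(4C_1^2)$. We require $\sigma$ to be so small, and then $L$ so
large, that the coefficient of $\nu_j$ in \eqref{eq:increment} is at most
$\tau$. Then $|V_j|\le C\eta\nu_j$. The function
\[
	W=\lim_{j\to\infty}W_j=|H|^2-I
\]
thus satisfies $|W|\le C\eta I$ on $\B$ by \eqref{eq:A}. For small $\eta$ we get
$|H|^2\asymp A$. If $\int_0^\infty a^2=\infty$, then $A(z)\to\infty$ as
$|z|\to1$, so $F:\B\to\C^N$ is proper.

Assume from now on that $\int_0^\infty a^2<\infty$. Then $T_k\to0$. The
Lipschitz condition gives
\begin{equation}\label{eq:slow}
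	T_k\ge\frac{a_k^2}{2\delta},
\end{equation}
so $a_k\to0$ as well. By \eqref{eq:T}, the series defining $W$ and the series
$I=\sum_j\int_{Q_j}a^2|\psi_p|^2d\lambda$ converge uniformly on
$\overline\B$. Hence $W$ and $I$ are continuous on $\overline\B$. We claim that
$W=0$ on $b\B$ if $\delta$ is small enough.

With $C_\sigma$ as in \eqref{eq:Wj}, choose $M=M(n,\eta,\sigma)$ so large that
\[
	2\eta\,(C_\sigma/M)^{2n+3}\le\tau .
\]
Suppose that $W(\zeta)>0$ for some $\zeta\in b\B$. Since $W_1=0$ and
$a_j\to0$, there is a largest index $k$ with $W_k(\zeta)\le Ma_k^2$.
We assert that
\begin{equation}\label{eq:drift}
	V_j(\zeta)\le-\eta\mu_j(\zeta)+2\tau\nu_j(\zeta)\qquad\text{for all }j>k .
\end{equation}
If $\theta_j=1-\eta$, this follows from \eqref{eq:increment}. If
$\theta_j=1+\eta$, then $W_j(p_j)\le0$ by (C), whereas $W_j(\zeta)>Ma_j^2$.
By \eqref{eq:Wj} we get $|u_j(\zeta)|\le(C_\sigma/M)^2$, and hence
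$2\eta\mu_j(\zeta)\le\tau\nu_j(\zeta)$. Together with \eqref{eq:increment},
this again gives \eqref{eq:drift}.

For $j=k$, the inequality in \eqref{eq:drift} holds after adding
$2\eta\mu_k(\zeta)\le Ca_k^2$ to its right hand side. Summing over $j\ge k$ and
using \eqref{eq:T} and \eqref{eq:slow}, we find that
\[
	W(\zeta)\le(M+C)a_k^2-\frac{\eta T_k}{C_1}+2\tau C_1T_k
	\le\Bigl(M+C-\frac{\eta}{4C_1\delta}\Bigr)a_k^2 .
\]
For $\delta<\eta/(4C_1(M+C))$ the right hand side is negative,
a contradiction. If $W(\zeta)<0$, we take the largest $k$ with
$W_k(\zeta)\ge-Ma_k^2$ and apply the same argument to $-W_j$ and $-V_j$,
interchanging the two values of $\theta_j$. This proves the claim.

The functions $|P|^2$ and $I$ are invariant under unitary rotations. It follows
that $|F|^2=a(0)^2|P|^2+I+W$ extends continuously to $\overline\B$ and has a
constant value $R^2$ on $b\B$. Since $|F|^2$ is strongly plurisubharmonic,
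$|F|<R$ on $\B$. Thus $F$ maps $\B$ properly into the ball of radius $R$.
\end{proof}

\section{Pinched curvature and sharp growth rates}\label{sec:applications}

We now prove the results stated in the introduction.
Theorem \ref{th:pinched} is the case $a\equiv1$ of Theorem \ref{th:main}.

\begin{proof}[Proof of Corollary \ref{cor:homogeneous}]
For a product as in the corollary, take the identity on the flat factor and
suitable multiples of the maps from Theorem \ref{th:pinched} on the others.

Conversely, let $F_\nu:X\to\C^{N_\nu}$ be $\epsilon_\nu$-isometric with
$\epsilon_\nu\to0$. We may assume that all $F_\nu$ vanish at a fixed point.
The kernels $\langle F_\nu(x),F_\nu(y)\rangle$ are positive semidefinite,
holomorphic in $x$, antiholomorphic in $y$, and locally uniformly bounded.
By Montel's theorem, a subsequence converges to a kernel $k(x,y)$ with the same
properties, and the Levi form of $k(x,x)$ is the metric of $X$. An orthonormal
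basis of the Hilbert space with reproducing kernel $k$ defines an isometric
holomorphic immersion $X\to\ell^2(\C)$. By \cite[Theorem 1]{DIL}, a
homogeneous K\"ahler manifold admitting such an immersion is a product of a
flat $\C^k$ and rescaled complex hyperbolic spaces.
\end{proof}

For the remaining results we restate Theorem \ref{th:main} in terms of the
intrinsic distance.

\begin{corollary}\label{cor:profile}
Let $N$ and $\delta$ be as in Theorem \ref{th:main}, and let
$h:[0,\infty)\to(0,\infty)$ be $\delta$-Lipschitz. Define
$s:\B\to[0,\infty)$ by
\[
	t(z)=\int_0^{s(z)}\frac{dx}{h(x)} .
\]
Then there is a complete injective holomorphic immersion $F:\B\to\C^N$ whose
intrinsic distance $r$ from the origin and sectional curvature satisfy
\[
	(1-\epsilon)s\le r\le(1+\epsilon)s,\qquad
	-\frac{4+\epsilon}{h(s)^2}\le K_F\le-\frac{1-\epsilon}{h(s)^2}.
\]
It is a proper map to a ball of finite radius if $\int_0^\infty h<\infty$, and
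to $\C^N$ otherwise.
\end{corollary}

\begin{proof}
Since $h(x)\le h(0)+\delta x$, the map $s\mapsto t=\int_0^sdx/h(x)$ is a
bijection of $[0,\infty)$. Define $a(t)=h(s)$. Then $ds=a\,dt$, and
$(\log a)'(t)=h'(s)$ almost everywhere. So $\log a$ is $\delta$-Lipschitz and
$\int a^2dt=\int h\,ds$. Let $F$ be given by Theorem \ref{th:main}. By (i),
every path from $0$ to $z$ has induced length at least $(1-\epsilon)s(z)$, and
the radial one has length at most $(1+\epsilon)s(z)$. In particular, $F$ is
complete. The other assertions follow from (ii) and (iii).
\end{proof}

The converse implications rest on three known facts about a complete connected
Riemannian manifold $X$.
\begin{enumerate}[\rm (1)]
\item If $\mathrm{Ric}\ge-\kappa(r)^2$, where $\kappa$ is positive, continuous,
and nondecreasing with $\int^\infty dr/\kappa(r)=\infty$, then $X$ is
stochastically complete (Hsu \cite{Hsu}).
\item If the volume $V(r)$ of the geodesic balls about a point satisfies
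$\int^\infty r\,dr/\log V(r)=\infty$, then $X$ is stochastically complete
(Grigor'yan \cite[Theorem 9.1]{Grigoryan}).
\item If $X$ is stochastically complete, then $\inf_X\Delta\phi\le0$ for every
$C^2$ function $\phi$ which is bounded above (Pigola, Rigoli, and Setti
\cite{PRS}).
\end{enumerate}
A minimal immersion $G$ into a Euclidean space satisfies
$\Delta|G|^2=2\dim_\R X$. By (3), a complete bounded minimal submanifold is
therefore stochastically incomplete.

\begin{proof}[Proof of Theorem \ref{th:growth}]
Complex submanifolds are minimal, so (b) implies (c). Facts (1) and (3) show
that (c) implies (a).

Assume (a), and take $N$ and $\delta$ from Theorem \ref{th:main} with
$\epsilon=\frac12$. Set $h_0(x)=3/\kappa(x/2)$ for $x\ge0$ and $h_0(x)=h_0(0)$
for $x<0$. With $D=h_0(0)/\delta$, define
\[
	h(s)=\frac1D\int_{s-D}^sh_0(x)\,dx .
\]
Then $h$ is nonincreasing and $\delta$-Lipschitz, and
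$h_0(s)\le h(s)\le h_0(s-D)$. Hence $h$ is integrable and tends to $0$.
Corollary \ref{cor:profile} gives a complete proper embedding $F$ of $\B$ into
a ball, with $r\ge s/2$ and
\[
	-\kappa(r)^2\le-\kappa(s/2)^2\le-\frac9{h(s)^2}\le K_F\le-\frac1{2h(s)^2}.
\]
This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Necessity follows from (2) and (3). For sufficiency, set
$\kappa(r)=\omega(r)/(2nr)$ for $r\ge1$ and $\kappa(r)=\kappa(1)$ for $r<1$.
Let $F$ and $h$ be as in the preceding proof. The intrinsic ball of radius
$r\ge1$ about the origin lies in $\{s\le2r\}$, and on this set
\[
	t\le\int_0^{2r}\frac{dx}{h(x)}\le\frac{2r\kappa(r)}3=\frac{\omega(r)}{3n}.
\]
A ball of radius $t$ in $(\B,g)$ has volume at most $Ce^{2nt}$, and
$|dF|_g\le\frac32h(0)$. So the intrinsic ball has volume
$O(e^{2\omega(r)/3})$, which is at most $e^{\omega(r)}$ for large $r$.
\end{proof}

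Condition (A) is the reason for the high codimension in our results. By Yang's
theorem on hypersurfaces \cite{Yang}, some restriction on the codimension is
necessary for pinched negative curvature.

\begin{problem}\label{prob:codim}
What is the least $N$ such that $\C^N$ contains a closed $n$-dimensional complex
submanifold with pinched negative sectional curvature? For which functions
$\kappa$ is there a complete bounded minimal surface in $\R^3$ with Gauss
curvature at least $-\kappa(r)^2$?
\end{problem}

\end{document}
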